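\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\snr}{{\sf snr}}
\newcommand{\Rel}{\mathrm{Rel}}

\begin{document}

\title{Small doubling and the degrees of freedom\\
of Gaussian networks with arbitrary channel gains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The degrees of freedom of the $K$-user Gaussian interference channel are
characterized by a single-letter formula for every real or complex channel
matrix. In particular, the Diophantine hypothesis is removed from the
information-dimension formula of Wu, Shamai and Verd\'u (2015), and the fully
connected channels with $K/2$ degrees of freedom are identified exactly.
These results follow from a comparison inequality between an arbitrary
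Gaussian network and a noiseless network with a finite input alphabet, whose
two sides differ only by a doubling exponent of the alphabet. Relays,
feedback, multiple antennas and general message sets are allowed. For every
such network, the limit defining the degrees of freedom is shown to exist,
and to depend on the gains only through the integer polynomial relations they
satisfy. Constant, algebraically independent gains are shown to give the same
degrees of freedom as i.i.d.\ continuous fading known to all nodes.
\end{abstract}

\section{Introduction}

A {\it Gaussian network} over $\F\in\{\mathbb R,\mathbb C\}$ has finitely many
nodes, which among them own $t$ transmit antennas and $r$ receive antennas.
At each time, receive antenna $i$ observes
\[
Y_i=\sum_{j=1}^t g_{ij}X_j+\sigma Z_i,\qquad \sigma=\snr^{-1/2}.
\]
The gain matrix $G=(g_{ij})$ is known to all nodes. The $Z_i$ are standard
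Gaussians in $\F$ (circularly symmetric if $\F=\mathbb C$, with
$\E|Z_i|^2=1$), independent across antennas and time. There are finitely many
independent, uniform messages. Each is given to some nodes and is demanded by
one or more other nodes. The inputs of a node may depend on its messages and
on its past observations, and a code of length $n$ must satisfy
$\frac1n\sum_{\tau=1}^n\E|X_j(\tau)|^2\le1$ for each $j$.

For nonnegative weights $\mu=(\mu_k)$, let $C_\mu(G,\snr)$ be the supremum of
$\sum_k\mu_kR_k$ over the rate vectors achievable with vanishing average error
probability. Write $\kappa=1$ if $\F=\mathbb R$ and $\kappa=2$ if
$\F=\mathbb C$. The {\it degrees of freedom} are
\begin{equation}\label{eq:dof}
d_\mu(G):=\lim_{\snr\to\infty}\frac{C_\mu(G,\snr)}{L},
\qquad L:=\frac\kappa2\log\snr .
\end{equation}
We write $d(G)$ when all the weights equal $1$. The usual definition has an
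upper limit in \eqref{eq:dof}. That the limit exists is one of our results.

\subsection{Interference channels with arbitrary gains}

In the {\it $K$-user interference channel} there are $K$ single-antenna
transmitters and $K$ separate single-antenna receivers, and transmitter $i$
has one message, for receiver $i$. If no gain vanishes and $K\ge2$, then
$d(G)\le K/2$~\cite{HN}. For real $G$, equality holds almost
everywhere~\cite{MGMK}, but when $K\ge3$ it fails at every rational
matrix~\cite{EO}. So $d(G)$ is sensitive to the arithmetic of the gains, and
the difficulty in characterizing it lies in a set of measure zero.

Wu, Shamai and Verd\'u~\cite{WSV} gave a formula for $d(G)$ in terms of the
information dimension $\dim(X):=\lim_{m\to\infty}H(\lfloor mX\rfloor)/\log m$,
where $H$ is the Shannon entropy. Stotz and B\"olcskei~\cite{SB} recast it in
terms of entropies alone. Both expressions are lower bounds for every real
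$G$. The converse was obtained under a Diophantine hypothesis, which covers
almost all matrices and those with algebraic cross gains. The general case was
left open. It is not obvious what to expect there: A Liouville number, for
example, is indistinguishable from a rational over enormous ranges of $\snr$,
and from a typical real number over others. Our first result says that no
hypothesis is needed.

\begin{theorem}[Single-letter formula]\label{thm:formula}
For the $K$-user interference channel with any real or complex matrix $G$,
\begin{equation}\label{eq:formula}
d_\mu(G)=\sup\frac{\sum_i\mu_i\,[H(S_i)-H(T_i)]}{\max_iH(S_i)},
\qquad S_i=\sum_jg_{ij}W_j,\quad T_i=\sum_{j\ne i}g_{ij}W_j,
\end{equation}
where the supremum is over independent, finitely supported $W_1,\ldots,W_K$ in
$\F$, and $0/0=0$. For every real $G$ we also have,
\begin{equation}\label{eq:wsv}
d(G)=\sup\sum_i\Big[\dim\Big(\sum_jg_{ij}X_j\Big)
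-\dim\Big(\sum_{j\ne i}g_{ij}X_j\Big)\Big],
\end{equation}
the supremum being over independent real $X_j$ with
$H(\lfloor X_j\rfloor)<\infty$ for which these dimensions exist.
\end{theorem}

As an application, we determine exactly when the bound $K/2$ is attained.
Multiplying rows or columns of $G$ by nonzero constants does not change
\eqref{eq:formula}. So, if $K\ge3$ and no gain vanishes, we may assume that,
\begin{equation}\label{eq:normal}
g_{1j}=g_{j1}=1\quad\text{for all }j\ge2,\qquad g_{23}=1 .
\end{equation}

\begin{theorem}[Full degrees of freedom]\label{thm:half}
Let $K\ge3$, and let $G$ be a real or complex matrix with nonzero entries,
normalized as in \eqref{eq:normal}. Then $d(G)=K/2$ if and only if none of the
direct gains $g_{ii}$ belongs to the field $\mathbb Q(g_{jk}:j\ne k)$.
\end{theorem}

For three users, the condition is simply that
$g_{11},g_{22},g_{33}\notin\mathbb Q(g_{32})$. For real channels, sufficiency
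is essentially contained in~\cite{SB,Gul}. The new part is necessity for every
matrix. Theorems~\ref{thm:formula} and~\ref{thm:half} are proved in
Section~\ref{s:ic}.

\subsection{General networks}

Theorem~\ref{thm:formula} reflects a property of all Gaussian networks. Fix
the nodes, antennas and message demands, and let $\Rel(G)$ be the set of
polynomials $p$ in $rt$ variables, with integer coefficients, such that
$p(G)=0$. Write $\|p\|_1$ for the sum of the absolute values of the
coefficients of $p$.

\begin{theorem}[Degrees of freedom are algebraic]\label{thm:alg}
For every Gaussian network, the limit \eqref{eq:dof} exists and is finite.
Moreover, for each $\epsilon>0$ there is an $M=M(\epsilon,r,t)$ such that, if
$\Rel(G)$ and $\Rel(G')$ contain the same polynomials with $\deg p\le M$ and
$\|p\|_1\le M$, then,
\[
d_\mu(G')\le(1+\epsilon)\,d_\mu(G)\qquad\text{for all }\mu .
\]
In particular, $\Rel(G)=\Rel(G')$ implies $d_\mu(G)=d_\mu(G')$. Each of the
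two networks may be real or complex.
\end{theorem}

Thus the degrees of freedom are unchanged if a field automorphism is applied
to the gains. If the gains are rational functions, over $\mathbb Q$, of one
transcendental number, it does not matter which one. All matrices with
algebraically independent entries have the same degrees of freedom, and the
matrices that deviate from this value by more than a factor $1+\epsilon$ lie
on an algebraic hypersurface.

Many results on degrees of freedom were first obtained for time-varying gains,
with constant gains requiring a separate number-theoretic argument; compare,
e.g., \cite{CJ} with~\cite{MGMK}. The next theorem makes this transfer
automatic, in both directions.

\begin{theorem}[Fading and constant gains]\label{thm:fading}
Suppose the gain matrix at time $\tau$ is $G(\tau)$, where the $G(\tau)$ are
i.i.d., independent of the messages and the noise, and
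$\E\log(1+\|G(1)\|)<\infty$. Suppose every node learns $G(\tau)$ either just
before time $\tau$, or before transmission begins. If $\Rel(G(1))=\Rel(G)$
almost surely for some fixed $G$, then the limit \eqref{eq:dof} for the fading
network exists and equals $d_\mu(G)$.
\end{theorem}

The last hypothesis holds, for instance, when $G(1)$ has a density and the
entries of $G$ are algebraically independent. Theorems~\ref{thm:alg}
and~\ref{thm:fading} are proved in Section~\ref{s:comp}.

These results do not evaluate $d_\mu(G)$ in closed form. Even for integer
gains, the supremum in \eqref{eq:formula} is a hard extremal problem in
additive combinatorics~\cite{SB}. Nor do we claim that the convergence in
\eqref{eq:dof} is uniform in $G$.

\subsection{Ideas and techniques}

Our approach resembles that of Gavalakis, Kontoyiannis and
Madiman~\cite{GKM}. To compare a Gaussian input with an arbitrary one, they
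replace the Gaussian by a normalized sum of many independent copies of
suitably chosen random variables, and bound the entropy of that sum from
below. This gives a multiplicative comparison with capacity. They also use the
doubling constant, together with the submodularity of the entropy of sums, to
quantify the effect of exchanging a summand for a Gaussian.

We use a similar submodularity argument at high rather than low $\snr$. Our stand-in for the
Gaussian is a normalized sum $V$ of order $\log\snr$ independent copies of a
{\it discrete} random variable, with random weights. Since the summands are
discrete, a decoding argument takes the place of the entropy power
inequalities used in~\cite{GKM}. It shows that, at the noise level, $V$ has
almost as much entropy as a Gaussian. Therefore a noisy version of $X-V$
carries little information about $X$, for any input $X$. This is the mechanism
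behind the half-bit bound of Zamir and Erez~\cite{ZE}. Once this side
information is supplied, $X$ can be replaced by the summands of $V$, on which
the channel acts by exact arithmetic. The remaining loss is a doubling
exponent of their alphabet, and it can be made arbitrarily small. The random
weights are the reason why no Diophantine estimate is needed.

\section{Preliminaries}

Logarithms are natural, $h$ is differential entropy, and $\|G\|$ is the
Frobenius norm. We write $Z$ for a standard Gaussian in $\F$, independent of
everything else.

We use two known entropy inequalities for sums.

\begin{lemma}{\em\cite{KV,Tao}}\label{lem:sums}
For independent, finitely supported $U,V,W$ in an abelian group,
\begin{align}
H(U+V+W)+H(V)&\le H(U+V)+H(V+W),\label{eq:submod}\\
H(U-V)&\le3H(U+V)-H(U)-H(V).\label{eq:sumdiff}
\end{align}
\end{lemma}

The next statement is the conditional form of the strong functional
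representation lemma of Li and El Gamal. We have weakened their bound of
$I+\log_2(I+1)+4$ bits.

\begin{lemma}{\em\cite{LEG}}\label{lem:sfrl}
Let $X,O,\Theta$ take values in Polish spaces, with $I=I(X;O|\Theta)<\infty$.
There is a random variable $\Xi$, independent of $(X,\Theta)$, and a function
$f$, such that $(X,\Theta,f(X,\Theta,\Xi))$ has the law of $(X,\Theta,O)$ and,
\[
H\big(f(X,\Theta,\Xi)\,\big|\,\Theta,\Xi\big)\le2I+4 .
\]
\end{lemma}

We also need a standard outer-coding argument. It applies to all the
memoryless networks in this paper.

\begin{lemma}\label{lem:outer}
Suppose a scheme uses a network $n$ times to carry $B$ independent copies of
the messages, the $k$th message being uniform on $M_k$ values. The scheme may
use shared randomness and, if the network is Gaussian, its inputs always
satisfy $|X_j|\le1$. If each copy of each message is decoded at each of its
destinations with error probability at most $\eta$, then the rates
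$\frac Bn[(1-\eta)\log M_k-\log2]_+$ are achievable.
\end{lemma}

\begin{proof}
Repeat the scheme with fresh randomness. When all the messages fed into it are
i.i.d.\ uniform, the $B$ copies of message $k$ and their estimates at a given
destination are linked by a memoryless channel. By the independence of the
copies and Fano's inequality, its mutual information is at least
$B[(1-\eta)\log M_k-\log2]$. Use an independent, i.i.d.\ uniform random
codebook for each $k$, with joint typicality decoding. On average over the
codebooks, the scheme is indeed fed i.i.d.\ uniform messages, so the error
probability vanishes at all smaller rates. Finally, fix the codebooks and the
shared randomness.
\end{proof}

Now we introduce the sums that will stand in for a Gaussian. Throughout,
$\lambda=(\lambda_1,\ldots,\lambda_N)$ has i.i.d.\ entries, uniform on
$\{z\in\F:|z|\le1\}$, and,
\[
V(u):=\frac1N\sum_{\ell=1}^N\lambda_\ell u_\ell,\qquad u\in\F^N .
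\]
The map $V$ is linear, and $|V(u)|\le\max_\ell|u_\ell|$.

\begin{lemma}[Entropy of normalized sums]\label{lem:decode}
Fix $\eta>0$ and a finitely supported law on $\F$. Let $U=(U_1,\ldots,U_N)$
have i.i.d.\ entries with this law, independent of $\lambda$. Suppose that, as
$\sigma\to0$, we have $N=O(L)$ and $NH(U_1)\le(1-\eta)L$. Then $U$ can be
recovered from $(\lambda,V(U)+\sigma Z)$ with error probability tending to
zero, and,
\[
I(U;V(U)+\sigma Z\,|\,\lambda)=NH(U_1)-o(L).
\]
\end{lemma}

\begin{proof}
We may assume that $U_1$ is not constant. Let $\delta>0$ be the least distance
between two points of its support, let $P$ be the mass function of $U$, and
let $\mathcal T=\{u:P(u)\ge e^{-(1-\eta/2)L}\}$. Then
$|\mathcal T|\le e^{(1-\eta/2)L}$. Since $-\log P(U)$ has mean at most
$(1-\eta)L$ and variance $O(L)$, we have $U\in\mathcal T$ with probability
tending to one.

On observing $y=V(U)+\sigma Z$, the decoder looks for a unique
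$u\in\mathcal T$ with $|V(u)-y|\le\sigma L$. The vector $U$ satisfies this
inequality unless $|Z|>L$. Now condition on $U$ and $Z$, and take $u\ne U$ in
$\mathcal T$, so that $|u_\ell-U_\ell|\ge\delta$ for some $\ell$. Given the
other weights, the inequality $|V(u)-y|\le\sigma L$ confines $\lambda_\ell$ to
a ball of radius at most $\sigma LN/\delta$. This has probability at most
$(\sigma LN/\delta)^\kappa=e^{-L}(LN/\delta)^\kappa$. The union over
$\mathcal T$ therefore has probability at most
$e^{-\eta L/2}(LN/\delta)^\kappa\to0$. The last assertion follows from Fano's
inequality.
\end{proof}

\section{Comparison with noiseless networks}\label{s:comp}

For a finite set $A\subset\F$, the {\it noiseless network} $(G,A)$ has the
same nodes, antennas and message demands as the Gaussian network, with inputs
$U_j\in A$ and outputs $S_i=\sum_jg_{ij}U_j$. Let $C^0_\mu(G,A)$ be its largest
achievable weighted sum rate. This is finite, because the output alphabets are
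finite.

\begin{theorem}[Comparison inequality]\label{thm:comp}
Let $A\subset\F$ be a finite set with $|A|\ge2$, and let $b\ge2$ satisfy
$|g_{i1}A+\cdots+g_{it}A|\le b$ for all $i$. Then:
\[
\frac{C^0_\mu(G,A)}{\log b}
\le\liminf_{\snr\to\infty}\frac{C_\mu(G,\snr)}L
\le\limsup_{\snr\to\infty}\frac{C_\mu(G,\snr)}L
\le\frac{C^0_\mu(G,A)}{\log|A|}.
\]
\end{theorem}

The two sides differ by the factor $\log b/\log|A|$, which measures the
doubling of $A$ under the rows of $G$. We prove the two bounds separately.
Rescaling $A$ does not affect the noiseless network, so we assume that
$|a|\le1$ for all $a\in A$. We also fix $\eta\in(0,1/2)$.

\subsection{The lower bound}\label{s:lower}

Let $(R_k)$ be achievable in the noiseless network. Choose a code of length
$n\ge1/\eta$ with error probability at most $\eta$ and
$\log M_k\ge n(R_k-\eta)$. Let $N=\lfloor(1-\eta)L/\log b\rfloor$.

We run $N$ independent copies of this code on $n$ uses of the Gaussian
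network, with $\lambda$ as shared randomness. At time $\tau$, the copies
prescribe a vector $U_j(\tau)\in A^N$ for antenna $j$, which transmits
$V(U_j(\tau))$. This has modulus at most $1$. By linearity, antenna $i$
receives
\[
V(S_i(\tau))+\sigma Z_i(\tau),\qquad S_i(\tau)=\sum_jg_{ij}U_j(\tau).
\]
It estimates $S_i(\tau)$, and hands the $N$ entries of the estimate to the $N$
copies of the code.

Consider the ideal run, in which the true $S_i(\tau)$ are always handed over.
There, the entries of $S_i(\tau)$ are i.i.d., are independent of $\lambda$ and
of the noise, and have a fixed law with entropy at most $\log b$. By
Lemma~\ref{lem:decode}, all $nr$ estimates are correct with probability
tending to one. On that event, the actual run coincides with the ideal one.
So for small $\sigma$ each copy fails with probability at most $2\eta$, and
Lemma~\ref{lem:outer} gives,
\[
C_\mu(G,\snr)\ge N\sum_k\mu_k\big[(1-2\eta)(R_k-\eta)-\eta\big].
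\]
Dividing by $L$, and letting $\sigma\to0$ and then $\eta\to0$, proves the
lower bound. \qed

\subsection{The upper bound}\label{s:upper}

Let $N=\lfloor(1-\eta)L/\log|A|\rfloor$, let $\sigma\le1$, and let $(R_k)$ be
achievable in the Gaussian network. Choose a code of length $n\ge1/\eta$ with
error probability at most $\eta$ and $\log M_k\ge n(R_k-\eta)$. We will
reproduce its operation exactly on the noiseless network.

\medskip\noindent
{\bf Step 1: Side information.}
Let $X=X_j(\tau)$ be one of the inputs of this code, with
$P_{j\tau}=\E|X|^2$. Let $U$ be uniform on $A^N$ and let
$\zeta_1,\ldots,\zeta_r$ be standard Gaussians, with $X,U,\lambda$ and the
$\zeta_i$ all independent. With $\gamma=1+\|G\|$, define $O=(O_1,\ldots,O_r)$
by,
\begin{equation}\label{eq:O}
O_i=X-V(U)+\frac\sigma\gamma\,\zeta_i .
\end{equation}
The differences $O_i-O_{i'}$ are independent of $(X,U,\lambda,\sum_i\zeta_i)$,
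so the average of the $O_i$ is a sufficient statistic. Writing
$\sigma'=\sigma/(\gamma\sqrt r)\le\sigma$, we obtain,
\begin{align}
I_{j\tau}:=I(X;O|\lambda)
&=h(X-V(U)+\sigma'Z\,|\,\lambda)-h(V(U)+\sigma'Z\,|\,\lambda)\nonumber\\
&\le\frac\kappa2\log\frac{P_{j\tau}+2}{\sigma'^2}
-I(U;V(U)+\sigma'Z\,|\,\lambda)\label{eq:maxent}\\
&\le L+\frac\kappa2\log\big(r\gamma^2(P_{j\tau}+2)\big)
-I(U;V(U)+\sigma Z\,|\,\lambda).\label{eq:side}
\end{align}
Here \eqref{eq:maxent} follows from the maximum entropy property of the
Gaussian and $|V(U)|\le1$, and \eqref{eq:side} from data processing. By
Lemma~\ref{lem:decode}, the last mutual information is $(1-\eta)L-o(L)$. By
Jensen's inequality and the power constraint, it follows that,
\begin{equation}\label{eq:small}
\frac1n\sum_{\tau=1}^nI_{j\tau}\le2\eta L\qquad\text{for all }j,
\end{equation}
once $\sigma$ is below a threshold that does not depend on the code.

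\medskip\noindent
{\bf Step 2: Reproducing one channel use.}
Suppose the inputs and outputs before time $\tau$ have been reproduced with
their correct joint law, jointly with the messages. The nodes can then compute
their inputs $X_j=X_j(\tau)$. Draw a fresh $\lambda$, common to all antennas.
For each $j$, draw a fresh $\Xi_j$ as in Lemma~\ref{lem:sfrl}, applied to
\eqref{eq:O} with $\Theta=\lambda$. All of these are shared randomness.

Antenna $j$ computes $O^{(j)}=f(X_j,\lambda,\Xi_j)$. It then draws
$U_j\in A^N$ from the conditional law of $U$ given
$(X,O,\lambda)=(X_j,O^{(j)},\lambda)$. By construction,
\[
O^{(j)}_i=X_j-V(U_j)+\frac\sigma\gamma\,\zeta_{ij},
\]
where, given the messages, the past and $\lambda$, the $\zeta_{ij}$ are i.i.d.\
standard Gaussians.

The antennas transmit the $U_j$ in $N$ uses of the noiseless network, so that
antenna $i$ receives $S_i=\sum_jg_{ij}U_j$. Suppose for the moment that it is
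also told $O^{(j)}$ for every $j$ with $g_{ij}\ne0$. Then it can compute,
\begin{equation}\label{eq:emulate}
V(S_i)+\sum_jg_{ij}O^{(j)}_i
=\sum_jg_{ij}X_j+\frac\sigma\gamma\sum_jg_{ij}\zeta_{ij}.
\end{equation}
The noise terms on the right are Gaussian with variance at most $\sigma^2$,
and they are independent for different $i$. Adding independent Gaussian noise
to bring each variance up to $\sigma^2$ produces outputs with exactly the
conditional law of the $Y_i(\tau)$. By induction, the whole code is
reproduced, and its error probability is still at most $\eta$.

\medskip\noindent
{\bf Step 3: Delivering the side information.}
By Lemma~\ref{lem:sfrl}, given the shared randomness, $O^{(j)}$ has a binary
prefix-free description of expected length at most
$(2I_{j\tau}+4)/\log2+1\le3I_{j\tau}+7$. If all other transmit antennas hold a
fixed symbol of $A$, then antenna $j$ can send one bit per use to every $i$
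with $g_{ij}\ne0$, without error.

Run $B$ independent copies of Step~2 in parallel. For each $(j,\tau)$, set
aside $\lceil B(3I_{j\tau}+8)\rceil\le B(3I_{j\tau}+9)$ such uses for the $B$
descriptions, before moving on to time $\tau+1$. By the law of large numbers,
applied to the run in which all descriptions are delivered, the probability
that any of these $nt$ allocations is exceeded tends to zero as $B\to\infty$.
So for large $B$ each copy fails with probability at most $2\eta$. By
\eqref{eq:small}, the noiseless network is used at most $Bn(N+6t\eta L+9t)$
times in all. Lemma~\ref{lem:outer} now gives,
\[
\sum_k\mu_k\big[(1-2\eta)(R_k-\eta)-\eta\big]
\le(N+6t\eta L+9t)\,C^0_\mu(G,A).
\]
Take the supremum over $(R_k)$, divide by $L$, and let $\sigma\to0$ and then
$\eta\to0$. This completes the proof of Theorem~\ref{thm:comp}. \qed

\subsection{Small doubling}

For $s\ge0$, let $\mathcal P_s$ be the set of integer polynomials $p$ in the
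variables $(x_{ij})$ with $\deg p\le s$ and $\|p\|_1\le t^s$. Let
$A_s=A_s(G):=\{p(G):p\in\mathcal P_s\}$. Then $A_0=\{-1,0,1\}$, the sets $A_s$
increase with $s$, and,
\[
g_{i1}A_s+\cdots+g_{it}A_s\subset A_{s+1}\qquad\text{for all }i .
\]

\begin{lemma}[Alphabets with small doubling]\label{lem:doubling}
For each $\epsilon>0$ there is an $s_0=s_0(\epsilon,r,t)$ such that, for every
$G$, some $s<s_0$ satisfies $\log|A_{s+1}|\le(1+\epsilon)\log|A_s|$.
\end{lemma}

\begin{proof}
Counting coefficients gives $\log|A_s|\le(s+1)^{rt}\log(3t^s)$. If the claimed
inequality failed for all $s<s_0$, we would have
$(1+\epsilon)^{s_0}\log3\le(s_0+1)^{rt}\log(3t^{s_0})$. This is false for
large $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Take $s$ as in Lemma~\ref{lem:doubling}. By Theorem~\ref{thm:comp}, the upper
and lower limits of $C_\mu(G,\snr)/L$ both lie in the interval,
\begin{equation}\label{eq:interval}
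\Big[\frac{C^0_\mu(G,A_s)}{\log|A_{s+1}|},\
\frac{C^0_\mu(G,A_s)}{\log|A_s|}\Big].
\end{equation}
Its right endpoint is at most $1+\epsilon$ times its left endpoint. Since
$\epsilon$ is arbitrary, the limit exists and is finite.

Now let $M=\max\{s_0,2t^{s_0}\}$, and let $G'$ be as in the theorem. For
$p,q\in\mathcal P_{s+1}$, we have $p(G)=q(G)$ if and only if $p(G')=q(G')$.
Hence,
\begin{equation}\label{eq:bij}
p(G)\longmapsto p(G')
\end{equation}
is a bijection from $A_{s+1}(G)$ to $A_{s+1}(G')$. It maps $A_s(G)$ onto
$A_s(G')$, and it maps $\sum_jg_{ij}p_j(G)$ to $\sum_jg'_{ij}p_j(G')$ whenever
all $p_j\in\mathcal P_s$. So the two noiseless networks differ only in the
names of their symbols. The interval \eqref{eq:interval} is then the same for
$G$ and $G'$, and it contains both $d_\mu(G)$ and $d_\mu(G')$.
\end{proof}

\subsection{Fading networks}

\begin{proof}[Proof of Theorem~\ref{thm:fading}]
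It suffices to show that, for each $s$, the upper and lower limits for the
fading network lie in \eqref{eq:interval}. Almost surely, \eqref{eq:bij}
identifies the noiseless network $(G,A_s(G))$ with $(G(\tau),A_s(G(\tau)))$.
Also, $G$ and $G(\tau)$ have the same zero entries. We repeat the two proofs
above, translating the symbols at time $\tau$ through this identification, and
rescaling $A_s(G(\tau))$ into the unit ball.

The scheme in Section~\ref{s:lower} then uses only the current gain matrix. In
the ideal run, the untranslated symbols are independent of $G(\tau)$. For
almost every value of $G(\tau)$, the error probability in
Lemma~\ref{lem:decode} tends to zero. By dominated convergence so does its
average, and the rest of the argument is unchanged.

For the upper bound we may assume that the gains are known in advance. In
Section~\ref{s:upper}, give each of the $B$ copies its own gain sequence,
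generated as shared randomness. Include this sequence in $\Theta$, set
$I_{j\tau}=I(X;O|\Theta)$, and take $\gamma=1+\|G(\tau)\|$. Conditionally on
the gains, \eqref{eq:side} holds with $P_{j\tau}$ the conditional power. Now
average over the gains and over $\tau$. The second term in \eqref{eq:side}
contributes $O(1)$, by Jensen's inequality and because $\E\log\gamma<\infty$.
The mutual information in \eqref{eq:side}, divided by $L$, is at most $1$ and
tends to $1-\eta$ for almost every $G(\tau)$. Dominated convergence gives
\eqref{eq:small}. In Step~2, antenna $i$ translates the entries of $S_i$ and
then forms \eqref{eq:emulate} with the gains $G(\tau)$. Step~3 is unchanged.
\end{proof}

\section{Interference channels}\label{s:ic}

\subsection{Proof of Theorem~\ref{thm:formula}}\label{s:formula}

Let $F_\mu$ denote the supremum in \eqref{eq:formula}.

First we show that $d_\mu(G)\ge F_\mu$. Take $W_1,\ldots,W_K$ with
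$\beta:=\max_iH(S_i)>0$, rescaled by a common factor so that $|W_j|\le1$. Let
$N=\lfloor(1-\eta)L/\beta\rfloor$. Use a superscript $N$ for vectors of $N$
independent copies, and set $X_j=V(W_j^N)$. Then
$Y_i=V(S_i^N)+\sigma Z_i$, and by Lemma~\ref{lem:decode},
\begin{align*}
I(X_i;Y_i|\lambda)
&=I(S_i^N;Y_i\,|\,\lambda)-I(T_i^N;V(T_i^N)+\sigma Z_i\,|\,\lambda)\\
&\ge N\,[H(S_i)-H(T_i)]-o(L).
\end{align*}
Fix a value of $\lambda$ for which the weighted sum of these mutual
informations is at least its average. For this $\lambda$, they are achievable
rates, by random coding and treating interference as noise. Letting
$\sigma\to0$ and then $\eta\to0$ proves the claim.

For the converse, take $A=A_s$ and $b=|A_{s+1}|$ from
Lemma~\ref{lem:doubling}, and consider codes of length $n$ for the noiseless
network. The codewords $U_j\in A^n$ are independent. With
$S_i=\sum_jg_{ij}U_j$ and $T_i=\sum_{j\ne i}g_{ij}U_j$, Fano's inequality
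gives,
\[
nR_i\le I(U_i;S_i)+o(n)=H(S_i)-H(T_i)+o(n),
\]
and clearly $H(S_i)\le n\log b$. Choose a linear functional $\phi:\F^n\to\F$
that is injective on the finite support of each $S_i$ and each $T_i$. The
scalars $W_j=\phi(U_j)$ are admissible in \eqref{eq:formula} and give the same
entropies. Therefore $C^0_\mu(G,A)\le F_\mu\log b$, and by
Theorem~\ref{thm:comp},
\[
d_\mu(G)\le F_\mu\,\frac{\log b}{\log|A|}\le(1+\epsilon)F_\mu .
\]
This proves \eqref{eq:formula}.

Finally, let $G$ be real. The right-hand side of \eqref{eq:wsv} is at most
$d(G)$ for every $G$, by the achievability result of~\cite{WSV}. For the other
direction we follow~\cite{SB} in using a theorem of Hochman~\cite{Hoch}: If
$S^{(0)},S^{(1)},\ldots$ are i.i.d.\ copies of a finitely supported real $S$,
then,
\[
\dim\Big(\sum_{\ell\ge0}\rho^\ell S^{(\ell)}\Big)
=\min\Big\{1,\frac{H(S)}{\log(1/\rho)}\Big\},
\]
for all $\rho\in(0,1)$ outside a set of Hausdorff dimension zero. Given
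$W_1,\ldots,W_K$ as above, take $X_j=\sum_\ell\rho^\ell W_j^{(\ell)}$. Let
$\log(1/\rho)$ decrease to $\beta$, avoiding the exceptional sets of all the
$S_i$ and $T_i$. The sum in \eqref{eq:wsv} then converges to the ratio in
\eqref{eq:formula}, with unit weights. \qed

\subsection{Bibliographical comments}

Before proving Theorem~\ref{thm:half}, we indicate the origins of the other
ingredients.

Deterministic approximations to Gaussian networks were developed
in~\cite{ADT,AK}. The models there quantize the signals and the gains at the
noise level, and so change with $\snr$. The network $(G,A)$ is fixed and keeps
the exact gains. Emulating one network by another, through parallel copies of
a code, is the method of~\cite{KEM}; see also~\cite{SA}. Constellations built
from polynomials in the gains come from~\cite{CJ,MGMK}, and
Lemma~\ref{lem:doubling} is the usual pigeonhole argument for polynomial
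growth. Lemma~\ref{lem:decode} is related to the random linear encoders
of~\cite{WV}.

Sumset inequalities were first applied to the bound $K/2$ by Etkin and
Ordentlich~\cite{EO}, and in entropic form in~\cite{WSV}. G\"ul et
al.~\cite{Gul} give an injectivity condition for each user to have half a
degree of freedom. It is sufficient for all real matrices, and its necessity
is established for almost all of them. The proof below uses the same kind of
sumset calculus.

Our results concern only the leading term of the capacity. At finite $\snr$,
the two-user capacity region is known to within one bit~\cite{ETW}; on the
finer question of whether Gaussian codebooks are exactly optimal,
see~\cite{Liu,CE}.

\subsection{Proof of Theorem~\ref{thm:half}}

Let $\mathbb K=\mathbb Q(g_{jk}:j\ne k)$. In the notation of
\eqref{eq:formula}, write $\Delta_i=H(S_i)-H(T_i)$ and $\beta=\max_iH(S_i)$.
Since no gain vanishes, for $i\ne j$ we have,
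\begin{equation}\label{eq:chain}
\Delta_j\le H(W_j)\le H(T_i)\le\beta-\Delta_i .
\end{equation}
Summing over pairs gives $\sum_i\Delta_i\le K\beta/2$, so $d(G)\le K/2$.

Suppose first that no $g_{ii}$ lies in $\mathbb K$. Apply
Lemma~\ref{lem:doubling} to $G$ with its diagonal replaced by zeros. This
gives a set $A\subset\mathbb K$ such that, when the $W_j$ are uniform on $A$,
each $H(T_i)\le(1+\epsilon)\log|A|$. Since $W_i,T_i\in\mathbb K$ and
$g_{ii}\notin\mathbb K$, the sum $S_i=g_{ii}W_i+T_i$ determines $(W_i,T_i)$.
Hence $\Delta_i=\log|A|$ and $\beta\le(2+\epsilon)\log|A|$, and so
$d(G)\ge K/(2+\epsilon)$ for every $\epsilon>0$.

Conversely, suppose $d(G)=K/2$. By Theorem~\ref{thm:formula}, there is a
sequence of choices of $W_1,\ldots,W_K$ with $\beta>0$, along which
$\sum_i\Delta_i=K\beta/2-o(\beta)$. By \eqref{eq:chain},
$\Delta_i+\Delta_j=\beta-o(\beta)$ for all $i\ne j$. Since $K\ge3$, it
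follows, using \eqref{eq:chain} again, that
\begin{equation}\label{eq:halves}
\Delta_i,\quad H(W_i),\quad H(T_i)\qquad\text{all equal}\quad
\beta/2+o(\beta).
\end{equation}

For two sequences of laws, write $U\prec V$ if $H(U+V)-H(V)=o(\beta)$ when $U$
and $V$ are taken independent. This relation is preserved when both sides are
multiplied by the same constant, and it is symmetric when
$H(U)=H(V)+o(\beta)$. By submodularity \eqref{eq:submod}, it has the following
properties, where all summands are independent:
\begin{enumerate}
\item[(a)] If $U\prec V$ and $V\prec W$, then $U\prec W$. Indeed,
$H(U+W)\le H(V+W)+H(U+V)-H(V)$.
\item[(b)] If $U\prec V$, then $U\prec V+V'$ for any $V'$.
\item[(c)] If $U\prec V$ and $U'\prec V$, then $U+U'\prec V$.
\end{enumerate}
For distinct $i,j,k$ we have $H(g_{ij}W_j+g_{ik}W_k)\le H(T_i)$, so
\eqref{eq:halves} gives,
\begin{equation}\label{eq:align}
g_{ij}W_j\prec g_{ik}W_k .
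\end{equation}
In view of \eqref{eq:normal}, the case $i=1$ says that $W_j\prec W_k$ for
distinct $j,k\ge2$, and the case $i=2$ gives $W_1\prec W_3\prec W_1$. By (a),
$W_j\prec W_k$ for all $j,k$, equal or not.

Write $W=W_1$. We claim that $E:=\{x\in\F:xW\prec W\}$ is a field. It contains
$0$ and $1$, and it contains $-1$ by \eqref{eq:sumdiff}. Let $x,y\in E$. Then
$xyW\prec xW\prec W$, so $xy\in E$. If $x\ne0$, then $W\prec xW$ by symmetry,
so $1/x\in E$. For sums, let $W',W''$ be independent copies of $W$. By data
processing and conditional independence given $W$,
\[
I\big(W;W'+W''+(x+y)W\big)\le I(W;W'+xW)+I(W;W''+yW)=o(\beta).
\]
This says that $(x+y)W\prec W'+W''$. Also $W'+W''\prec W$ by (c), so
$x+y\in E$, proving the claim.

For distinct $i,j\ge2$, \eqref{eq:align} with $k=1$ gives
$g_{ij}W\prec g_{ij}W_j\prec W$. So every cross gain lies in $E$, and
$\mathbb K\subset E$. Suppose some $g_{ii}\in\mathbb K$. Then
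$g_{ii}W_i\prec g_{ii}W\prec W$. By \eqref{eq:normal}, some $W_j$ appears in
$T_i$ with coefficient $1$, so $W\prec T_i$ by (b). Therefore
$g_{ii}W_i\prec T_i$, that is, $\Delta_i=o(\beta)$. This contradicts
\eqref{eq:halves}. \qed

\subsection{MIMO channels}

Vector interference channels were studied through information dimension
in~\cite{SBv}. Formula \eqref{eq:formula} also extends to them, with no
condition on the gains.

\begin{theorem}[MIMO: Single-letter formula]
Suppose transmitter $j$ has $t_j$ antennas, receiver $i$ has $r_i$ antennas,
and the gains between them form an arbitrary matrix
$G_{ij}\in\F^{r_i\times t_j}$. Then,
\[
d_\mu(G)=\sup\frac{\sum_i\mu_i\,[H(S_i)-H(T_i)]}{\max_{i,m}H(S_{i,m})},
\qquad S_i=\sum_jG_{ij}W_j,\quad T_i=\sum_{j\ne i}G_{ij}W_j,
\]
where the supremum is over independent, finitely supported $W_j\in\F^{t_j}$,
and $S_{i,m}$ is the $m$th coordinate of $S_i$.
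\end{theorem}

\begin{proof}
We follow Section~\ref{s:formula}. For the lower bound, let
$\beta=\max_{i,m}H(S_{i,m})$ and apply $V$ separately at each transmit
antenna. By Lemma~\ref{lem:decode}, each receive antenna recovers its own
$S_{i,m}^N$ with vanishing error probability. Fano's inequality then gives
$I(S_i^N;Y_i|\lambda)\ge NH(S_i)-o(L)$, as before. For the converse, apply
$\phi$ to the sequence sent by each antenna, choosing it to be injective on
the support of the sequence of every coordinate of each $S_i$ and $T_i$. All
the entropies are preserved, and the denominator is again at most $n\log b$.
\end{proof}

\end{document}
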